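\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\bn}{\mathbf{n}}

\begin{document}

\title{On the least covered points in the Dvoretzky covering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $I_n$ be independent, uniformly placed arcs on the circle. For arbitrary
decreasing lengths $\ell_n\to0$ and decreasing weights $a_n$, we find a
necessary and sufficient condition for $\sum a_n1_{I_n}(t)$ to diverge, almost
surely, at every point $t$. This answers Carleson's question on the rarity of
the arcs covering a point, in the form given to it by Fan and Kahane. Shepp's
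theorem is the case $a_n=1$. When $\ell_n=1/n$, we show that the least covered
points lie in $\log_2\log\log n+O(1)$ of the first $n$ arcs.
\end{abstract}
\maketitle

\section{Main Statement}

Let $1>\ell_1\ge\ell_2\ge\cdots$ be positive numbers tending to $0$. Let
$\omega_1,\omega_2,\dots$ be independent and uniform on
$\T=\mathbb R/\mathbb Z$, and let $I_n$ be the open arc with center $\omega_n$
and length $\ell_n$. Write $\chi_n$ for the indicator function of $I_n$, and put
$$
\Xi(t)=\{n:t\in I_n\},\qquad N_n(t)=\sum_{k\le n}\chi_k(t),\qquad
L_n=\sum_{k\le n}\ell_k.
$$
Dvoretzky \cite{Dv} (1956) asked when $\Xi(t)$ is infinite for all $t$. Shepp
\cite{Sh} (1972) proved that this has probability $1$ if
\begin{equation}\label{shepp}
\sum_{n=1}^\infty\frac1{n^2}e^{L_n}=\infty,
\end{equation}
and probability $0$ otherwise. Carleson then asked how large the infinite sets
$\Xi(t)$ are (see \cite{FK,BF}). Fan and Kahane \cite{FK} (1993) proposed to
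measure their rarity by series. Given a decreasing sequence $a_n\ge0$, when is
it true that
\begin{equation}\label{div}
P\Big(\forall t\in\T,\ \ \sum_{n=1}^\infty a_n\chi_n(t)=\infty\Big)=1\,?
\end{equation}
Here and below, ``decreasing'' and ``increasing'' are meant in the wide sense.

\medskip

Fan and Kahane studied the lengths $\ell_n=c/n$. For $c>1$, the number $N_n(t)$
is of order $\log n$ at every point, which decides \eqref{div}. Fan \cite{F}
(2002) and Barral and Fan \cite{BF} (2005) computed the dimension of the set of
points where $N_n(t)\sim bL_n$, and so answered Carleson's question on the
scale $L_n$. Near Shepp's threshold, the least covered points live on a much
smaller scale. To our knowledge, no criterion for \eqref{div} was known for
general lengths, and the order of $\min_tN_n(t)$ was unknown even for
$\ell_n=1/n$. Recent work has extended the covering criterion itself, to
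non-uniform centers (Fan and Karagulyan \cite{FKa}, Anttila and Myllyoja
\cite{AM}) and to balls in higher dimensions (Zhou \cite{Z}). Those criteria
decide whether $\Xi(t)$ is infinite, but not how sparse it can be.

\medskip

In this paper we solve problem \eqref{div} for all lengths. The answer involves
a modification of Shepp's series. For $B\subset\N$, let
$\ell(B)=\sum_{n\in B}\ell_n$.

\begin{defi}
A \emph{schedule} $\bn$ is a sequence of positive integers $n_1<n_2<\cdots$,
which may be empty, finite or infinite. Its counting function is
$\sigma(n)=\#\{j\ge1:n_j\le n\}$. Its \emph{blocks} are the sets
$B_j=(n_{j-1},n_j]\cap\N$, where $n_0=0$. A block $B$ is \emph{light} if
$\ell(B)<16$, and \emph{heavy} otherwise.
\end{defi}

\begin{defi}
Let $\Lambda=\{k_1<k_2<\cdots\}$ be what remains of $\N$ when the light blocks
are deleted. The \emph{Shepp series of the schedule} is
$$
\Sigma(\bn)=\sum_i\frac1{i^2}\,
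\frac{\exp(\ell_{k_1}+\cdots+\ell_{k_i})}
{\prod_{B\text{ heavy},\ B\subset[1,k_i]}\ell(B)}.
$$
\end{defi}

One should think of a point which is allowed to lie in one arc from each heavy
block, and on which the light blocks impose no constraint.

\begin{thm}\label{T1}
Let $(\ell_n)$ be any sequence as above.

{\rm(1)} Let $a_n\ge0$ be decreasing. Then \eqref{div} holds if and only if
$$
\Sigma(\bn)=\infty\quad\text{for every schedule such that}\quad
\sum_ja_{n_j}<\infty.
$$
Otherwise, almost surely $\sum a_n\chi_n(t)$ converges at some point.

{\rm(2)} Let $g(n)\ge1$ be increasing. If some schedule satisfies
$\sigma(n)=O(g(n))$ and $\Sigma(\bn)<\infty$, then almost surely some point
satisfies $N_n(t)=O(g(n))$. If no schedule does, then almost surely no point
does.
\end{thm}

For $a_n=1$ only finite schedules occur, and we get back \eqref{shepp}. Near the
threshold, the proof also gives sharp asymptotics. Let $\log^*n$ be the number
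of times the logarithm must be applied to $n$ to obtain a number at most $1$.

\begin{thm}\label{T2}
In each of the following cases there is almost surely a point $t_0$ such that
the stated estimate holds both for $M_n=\min_{t\in\T}N_n(t)$ and for
$M_n=N_n(t_0)$.

{\rm(1)} If $L_n=\log n+\beta\log\log n+O(1)$ with $\beta>-1$, then
$$
M_n=\frac{\log\log\log n}{\log\rho}+O(1),\qquad\text{where }
\rho=\frac{2+\beta}{1+\beta}.
$$

{\rm(2)} If $L_n=\log n-\log\log n+O(1)$, then $M_n=\log^*n+O(1)$.

{\rm(3)} If $L_n=\log n+(\log n)^\gamma+O(1)$ with $0<\gamma<1$, then
$$
M_n\sim\frac{(\log n)^\gamma}{(1-\gamma)\log\log n}.
$$
\end{thm}

The terms $O(1)$ in the conclusions are random. For $\beta<-1$ the circle is not
covered.

\begin{cor}\label{C1}
Let $\ell_n=1/n$ for large $n$, and let $a_n\ge0$ be decreasing. Then
\eqref{div} holds if and only if
$$
\sum_{n\ge16}\frac{a_n}{n\,\log n\,\log\log n}=\infty.
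$$
\end{cor}

Suppose now that the centers have a density $f$, with essential infimum $m_f$.
For $\ell_n=c/n$, it is proved in \cite{FKa} that the circle is covered exactly
when $cm_f\ge1$. The next theorem quantifies the case of equality, among others.

\begin{thm}\label{T3}
Suppose $m_f>0$. If \eqref{div}, or one of the lower bounds for $\min_tN_n(t)$
in Theorem \ref{T2}, holds for uniform centers and lengths $m_f\ell_n$, then it
holds for the density $f$ and lengths $\ell_n$. If $f=m_f$ almost everywhere on
some arc, then Theorems \ref{T1} and \ref{T2} hold in full, with $m_f\ell_n$ in
place of $\ell_n$ in their conditions.

In particular, for $\ell_n=c/n$ and any density with $cm_f=1$, almost surely
$\min_tN_n(t)\ge\log_2\log\log n-O(1)$.
\end{thm}

We use the two tools of Fan and Karagulyan \cite{FKa}: Billard's second moment
method \cite{Bi}, and the comparison of two laws of centers by splitting off a
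common part. In \cite{FKa} the two laws are given in advance. Here the second
law is obtained by tilting the first with a multiplicative martingale. The
comparison then controls what happens to the right of the first rarely covered
point. The idea of looking at such a first point is Shepp's, who used it for
uncovered points \cite{Sh}; see also \cite{K}. Our results have relatives on
trees. The iterated logarithm in Theorem \ref{T2}(1) with $\beta=0$ corresponds
to Bramson's theorem on the minimal displacement of a critical branching random
walk \cite{Br,DH}, and \eqref{div} is akin to the explosion problem of Pemantle
and Peres \cite{PP}. We do not use these results.

Sections 2 and 3 contain preliminary facts and two basic estimates. Section 4 is
devoted to the comparison principle. Sufficient conditions for every point to be
covered often are found in Section 5, and necessary ones in Section 6. The
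theorems are proved in Section 7.

\section{Counting functions}

\begin{lem}\label{abel}
Let $u_n,v_n\ge0$ satisfy $\sum_{k\le n}u_k\le K(1+\sum_{k\le n}v_k)$ for all
$n$. If $a_n\ge0$ is decreasing, then $\sum a_nu_n\le K(a_1+\sum a_nv_n)$.
\end{lem}

\begin{proof}
Apply the hypothesis to the initial segment $\{n:a_n>y\}$, and integrate over
$0<y<a_1$.
\end{proof}

We identify subsets of $\N$ with points of the compact space $\{0,1\}^\N$. A
family $\A$ of subsets of $\N$ is \emph{hereditary} if it contains all subsets
of its members. The main examples of closed hereditary families are
\begin{equation}\label{fam}
\Big\{E:\sum_{n\in E}a_n\le K\Big\},\qquad
\Big\{E:\ \forall n,\ \#(E\cap[1,n])\le h(n)\Big\}.
\end{equation}
Since the arcs are open, for a closed hereditary $\A$ the set of pairs
$(\omega,t)$ with $\Xi(t)\in\A$ is compact. So the events considered below are
measurable.

\begin{lem}\label{01}
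Consider one of the properties $\sum a_n\chi_n(t)<\infty$, $N_n(t)=O(g(n))$, or
$N_n(t)\le g(n)+O(1)$. The probability that some point of a given nondegenerate
closed arc has this property is $0$ or $1$. It is the same for all such arcs and
for $\T$.
\end{lem}

\begin{proof}
The event is a tail event. Its probability is invariant under rotation of the
arc, and finitely many rotated copies of the arc cover $\T$.
\end{proof}

Changing finitely many lengths does not affect these properties. Nor does it
affect the convergence of $\Sigma(\bn)$, since it changes finitely many blocks
and shifts the index $i$ by a bounded amount. \emph{From now on we assume that
$\ell_n\le1/4$ for all $n$.} We shall often use the inequality
$1/(1-2\ell_n)\le1+4\ell_n$.

\section{Two basic estimates}

\subsection{Billard's kernel for one block}
For $\lambda\ge16$ and $w\in\mathbb R$, let
$$
\phi_\lambda(w)=\frac{\lambda-w+w^2}{\lambda^2}
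=\frac{\lambda-\frac14+(w-\frac12)^2}{\lambda^2}.
$$
Then $\phi_\lambda(0)=1/\lambda$ and $\phi_\lambda(\lambda)=1$. By convexity,
$\phi_\lambda\le1$ on $[0,\lambda]$. Moreover
\begin{equation}\label{lip}
|(\log\phi_\lambda)'|\le(\lambda-1/4)^{-1/2}\le1/3.
\end{equation}

\begin{lem}\label{block}
Let $B\subset\N$ be finite, with $\lambda=\ell(B)\ge16$. Let $H_B(t)$ be the
event that $t$ lies in exactly one arc $I_n$ with $n\in B$. For $0\le u\le1/2$,
put
$$
s=\sum_{n\in B}(\ell_n-u)_+,\qquad w=\lambda-s=\sum_{n\in B}\min(\ell_n,u),
\qquad \varepsilon=4\sum_{n\in B}\ell_n^2.
$$
Then
$$
\frac{P(H_B(0)\cap H_B(u))}{P(H_B(0))^2}\le e^{s+2\varepsilon}\phi_\lambda(w).
$$
\end{lem}

\begin{proof}
First, $P(H_B(0))\ge\lambda\prod_B(1-\ell_n)$. The arc $I_n$ contains both $0$
and $u$ with probability $s_n=(\ell_n-u)_+$, and neither with probability
$z_n=1-2\ell_n+s_n$. On $H_B(0)\cap H_B(u)$, the two points lie either in the
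same arc or in two different arcs. Hence
$$
P(H_B(0)\cap H_B(u))\le\prod_Bz_n\cdot
\Big[\sum_B\frac{s_n}{z_n}+\Big(\sum_B\frac{\ell_n-s_n}{z_n}\Big)^2\Big].
$$
We have $1/z_n\le1+4\ell_n$ and
$z_n/(1-\ell_n)^2\le1+s_n(1+4\ell_n)$. So the ratio in the statement is at most
$e^{s+\varepsilon}\lambda^{-2}[s+\varepsilon+(w+\varepsilon)^2]$. Since
$\lambda^2\phi_\lambda\ge15$, \eqref{lip} gives
$$
s+\varepsilon+(w+\varepsilon)^2
=\lambda^2\phi_\lambda(w+\varepsilon)+2\varepsilon
\le\lambda^2\phi_\lambda(w)\,e^{\varepsilon/3+2\varepsilon/15}.
$$
The lemma follows.
\end{proof}

\subsection{The P\'olya--Knopp inequality}
This is classical \cite{HLP}. We recall the proof.

\begin{lem}\label{knopp}
For every bounded measurable function $\Psi$ on $(0,T)$,
$$
\int_0^T\exp\Big(\frac1u\int_0^u\Psi(v)\,dv\Big)du\le e\int_0^Te^{\Psi(v)}dv.
$$
\end{lem}

\begin{proof}
The mean of $\log v$ on $(0,u)$ is $\log u-1$. By Jensen's inequality applied to
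$\Psi(v)+\log v$, the integrand on the left is at most
$eu^{-2}\int_0^uve^{\Psi(v)}dv$. Integrate in $u$ and use Fubini's theorem.
\end{proof}

\section{A comparison principle}

\subsection{Coupling two laws of centers}
The next lemma is the construction behind \cite[Theorem 1.3]{FKa}, with laws
that may depend on $n$.

\begin{lem}\label{comp}
Let $F\subset\T$. For each $n$ in a set of indices, let $\mu_n,\nu_n$ be
probability measures on $\T$, and let $U_n$ be a Borel set containing every
center of an arc of length $\ell_n$ which meets $F$. Suppose that
$\mu_n|_{U_n}\le\nu_n|_{U_n}$. Then there are independent pairs of arcs
$(I_n,I_n')$ of length $\ell_n$, whose centers have laws $\mu_n$ and $\nu_n$,
such that $I_n\cap F\subset I_n'\cap F$.
\end{lem}

\begin{proof}
Write $\mu_n=\mu_n|_{U_n}+\mu_n|_{U_n^c}$ and
$\nu_n=\mu_n|_{U_n}+(\nu_n-\mu_n|_{U_n})$. With probability $\mu_n(U_n)$, give
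the two arcs a common center, drawn from the normalized common part. Otherwise
draw the centers from the two normalized remainders. In the second case $I_n$
misses $F$.
\end{proof}

\subsection{The first rarely covered point}
Put
$$
h_k(v)=(\ell_k-v)_+-4\ell_k\min(\ell_k,v).
$$
For $p=(p_k)\in[0,1]^\N$, $M\ge1$ and $E\subset\N$, define
$$
\Theta_{M,p}(E)=\int_0^{1/4}\exp\Big(\sum_{k\le M}(1-p_k)h_k(v)\Big)
\prod_{k\in E,\ k\le M,\ \ell_k>v}p_k\ dv.
$$

\begin{prop}\label{first}
Let $\A$ be a closed hereditary family, and suppose that
$\alpha=P(\exists t\in\T:\Xi(t)\in\A)>0$. Then there is a random set $\xi$, with
values in $\A$, such that
$$
\E\,\Theta_{M,p}(\xi)\le8/\alpha\qquad\text{for all }M\text{ and all }p.
$$
\end{prop}

It is important that the law of $\xi$ does not depend on $p$. We shall choose
$p$ in terms of that law.

\begin{proof}
Fix $N$, and call $t$ \emph{good} if $\Xi(t)\cap[1,N]\in\A$. By heredity and
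rotation invariance, $[0,1/4]$ contains a good point with probability at least
$\alpha/4$. Almost surely the endpoints of $I_1,\dots,I_N$ are distinct from each
other and from $0$ and $1/4$. Then the set of good points in $[0,1/4]$ is empty
or contains an interval. So a fine enough finite grid $D\subset[0,1/4]$ contains
a good point with probability at least $\alpha/8$. Let $\tau$ be the smallest
good point of $D$, when there is one.

Let $M\le N$. Put $q_k=1-p_k$ for $k\le M$ and $q_k=0$ for $k>M$, and let
$$
G(t)=\prod_{k\le M}\frac{1-q_k\chi_k(t)}{1-q_k\ell_k},\qquad
c_k(v)=1-\frac{q_k\min(\ell_k,v)}{1-\ell_k}\in(0,1].
$$
Note that $\E\,G(t)=1$. We claim that for $t\in D$ and $0<v\le1/4$,
\begin{equation}\label{claim}
\E\big[1_{\tau=t}\,G(t+v)\big]\ge
\prod_{k\le M}\frac{c_k(v)}{1-q_k\ell_k}\cdot
\E\Big[1_{\tau=t}\prod_{k\in\Xi(t),\ k\le M,\ \ell_k>v}p_k\Big].
\end{equation}

Condition on the set $S=\Xi(t)\cap[1,N]$ and on the centers $\omega_k$,
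$k\in S$. We may assume that $S\in\A$, since otherwise $\tau\ne t$. For
$k\in[1,N]\setminus S$ the centers are now independent, and the law $\mu_k$ of
$\omega_k$ is uniform on the positions for which $t\notin I_k$. Let $V_k$ be the
set of these positions for which $t+v\in I_k$. Then
$\mu_k(V_k)=\min(\ell_k,v)/(1-\ell_k)$. So
$$
\nu_k=c_k(v)^{-1}(1-q_k1_{V_k})\,\mu_k
$$
is a probability measure, and $\nu_k\ge\mu_k$ outside $V_k$.

An arc centered in $V_k$ is contained in $(t,3/4)$, so it misses $[0,t]$. Thus
Lemma \ref{comp} applies with $F=[0,t]$ and $U_k=\T\setminus V_k$. Under our
conditioning, $\tau=t$ means that no point of $D\cap[0,t)$ is good. By heredity,
this remains true when the sets $I_k\cap[0,t]$ are enlarged. Therefore
$P_\nu(\tau=t)\ge P_\mu(\tau=t)$, and
\begin{align*}
\E_\mu\Big[1_{\tau=t}\prod_{k\notin S}(1-q_k\chi_k(t+v))\Big]
&=P_\nu(\tau=t)\prod_{k\notin S}c_k(v)\\
&\ge P_\mu(\tau=t)\prod_{k\le M}c_k(v).
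\end{align*}
For $k\in S$ with $k\le M$, the factor $1-q_k\chi_k(t+v)$ is at least $p_k$, and
it equals $1$ if $\ell_k\le v$. This proves \eqref{claim}.

Write $w=\min(\ell_k,v)$. From $\log(1-y)\ge-y/(1-y)$ we get
$$
\log\frac{c_k(v)}{1-q_k\ell_k}\ge q_k\ell_k-\frac{q_kw}{1-2\ell_k}
\ge q_kh_k(v).
$$
Now sum \eqref{claim} over $t\in D$ and integrate over $v$. The left side is at
most $\E\int_\T G(t)\,dt=1$. Let $\xi_N$ have the law of $\Xi(\tau)\cap[1,N]$,
conditioned on the existence of $\tau$. We have shown that $\xi_N\in\A$ and that
$\E\,\Theta_{M,p}(\xi_N)\le8/\alpha$ for all $M\le N$ and all $p$.

By compactness, a subsequence of $(\xi_N)$ converges in law to some $\xi$. It
takes values in $\A$, because $\A$ is closed. Each $\Theta_{M,p}$ depends on
finitely many coordinates, so the inequality passes to the limit.
\end{proof}

\section{Sufficient conditions for covering every point often}

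\subsection{From a rarely covered point to a schedule}

\begin{prop}\label{sched}
Let $\xi$ be as in Proposition \ref{first}, and put $x_k=P(k\in\xi)$. There is a
schedule such that $\Sigma(\bn)<\infty$ and
\begin{equation}\label{count}
\sigma(n)\le K_0\,(1+x_1+\cdots+x_n)\qquad\text{for all }n,
\end{equation}
where $K_0$ is an absolute constant.
\end{prop}

\begin{proof}
Write $x(J)=\sum_{k\in J}x_k$.

\emph{Step 1: the schedule.} Cut $\N$ into consecutive intervals $J$, called
\emph{stages}, by ending each stage as soon as $x(J)\ge1/4$. There may be a last,
infinite stage. A finite stage satisfies $1/4\le x(J)\le5/4$. Every proper
initial segment $J'$ of a stage satisfies $x(J')<1/4$.

Let $R=e^{300}$. If $J$ is finite and $\ell(J)<R$, cut $J$ into at most $R+1$
consecutive blocks $B$ with $\ell(B)<2$. These are light. If $J$ is finite and
$\ell(J)\ge R$, call $J$ \emph{large}, and cut it into $12$ consecutive blocks
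$B$ with $\ell(B)\ge\sqrt{\ell(J)}$. These are heavy, and the product of their
masses $\ell(B)$ is at least $\ell(J)^6$. The right endpoints of all these blocks
form our schedule. At most $1+4x([1,n])$ stages meet $[1,n]$, which gives
\eqref{count}.

The set $\Lambda=\{k_1<k_2<\cdots\}$ is the union of the large stages and of the
infinite stage, if there is one. Let $\mathcal J_i$ be the set of large stages
contained in $[1,k_i]$. It is enough to prove that
\begin{equation}\label{goal}
\sum_i\frac{e^{D_i}}{i^2}<\infty,\qquad\text{where}\quad
D_i=\ell_{k_1}+\cdots+\ell_{k_i}-6\sum_{J\in\mathcal J_i}\log\ell(J).
\end{equation}

\emph{Step 2: the choice of $p$.} Let
$\Lambda'=\{k\in\Lambda:x_k\le\ell_k/200\}$. Take $p_k=x_k/\ell_k$ for
$k\in\Lambda'$, and $p_k=1$ otherwise. Almost surely $p_k>0$ for all $k\in\xi$.

For $0<u\le1/16$, let $b_k(u)$ be the mean of $h_k$ on $(0,u)$, and let
$\theta_k(u)=\min(1,\ell_k/u)$ be the mean of $1_{v<\ell_k}$. The mean of
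$(\ell_k-v)_+$ is at least $\ell_k\theta_k/2$, and also at least $\ell_k-u/2$.
The subtracted term in $h_k$ is at most $4\ell_ku\theta_k$. Hence
\begin{equation}\label{b}
b_k(u)\ge\ell_k\theta_k(u)/4\qquad\text{and}\qquad b_k(u)\ge\ell_k-2u.
\end{equation}
By Proposition \ref{first} and Lemma \ref{knopp}, for every $M$,
\begin{equation}\label{W}
\int_0^{1/16}\E\,e^{W(u)}\,du\le\frac{8e}{\alpha},
\end{equation}
where
$$
W(u)=\sum_{k\in\Lambda',\ k\le M}(1-p_k)b_k(u)
-\sum_{k\in\xi\cap\Lambda',\ k\le M}\theta_k(u)\log\frac1{p_k}.
$$

\emph{Step 3: a lower bound for $W$.} Fix $i\ge16$ with $k_i\le M$, and
$u\in(\frac1{i+1},\frac1i]$. We split $\Lambda\cap[1,M]$ into three parts. The
first, $\Lambda_1$, is the union of the stages in $\mathcal J_i$. The second,
$\Lambda_2$, is the rest of $\Lambda\cap[1,k_i]$. The third is
$\Lambda_3=\Lambda\cap(k_i,M]$. Let $Y_1,Y_2,Y_3\ge0$ be their contributions to
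the second sum in $W(u)$.

The set $\Lambda_2$ is empty or a proper initial segment of a stage. So
$x(\Lambda_2)<1/4$, and $P(Y_2\ne0)\le1/4$.

For $J\in\mathcal J_i$ and $k\in J$ with $x_k>0$, the inequality $\log y\le y$
gives
$$
x_k\log\frac{\ell_k}{x_k}\le x_k\log\ell(J)+\frac{\ell_k}{\ell(J)}.
$$
Therefore $4\,\E Y_1\le\sum_{J\in\mathcal J_i}(5\log\ell(J)+4)$.

On $\Lambda'$ we have $p_k\log(1/p_k)\le1/32$ and $1-p_k\ge1/2$. By the first
inequality in \eqref{b},
$$
4\,\E Y_3\le\frac18\sum_{k\in\Lambda_3\cap\Lambda'}\ell_k\theta_k(u)
\le\sum_{k\in\Lambda_3\cap\Lambda'}(1-p_k)b_k(u).
$$

By Markov's inequality, with probability at least $1/4$ we have simultaneously
$Y_2=0$, $Y_1\le4\,\E Y_1$ and $Y_3\le4\,\E Y_3$. On this event the total
contribution of $\Lambda_3$ to $W(u)$ is nonnegative. The second inequality in
\eqref{b} then gives
$$
W(u)\ge\sum_{k\in\Lambda',\ k\le k_i}(\ell_k-x_k-2u)
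-\sum_{J\in\mathcal J_i}(5\log\ell(J)+4).
$$
The first sum has at most $i$ terms, and $\ell_k<200x_k$ on
$\Lambda\setminus\Lambda'$. So this sum is at least
$$
\ell_{k_1}+\cdots+\ell_{k_i}-200\,x(\Lambda_1\cup\Lambda_2)-2
\ge\ell_{k_1}+\cdots+\ell_{k_i}-250\,\#\mathcal J_i-52.
$$
Since $\log\ell(J)\ge300$ for large stages, we get $W(u)\ge D_i-52$ on this
event. Thus $\E\,e^{W(u)}\ge\frac14e^{D_i-52}$, and \eqref{W} yields
$$
\sum_{i\ge16,\ k_i\le M}\frac{e^{D_i}}{i(i+1)}\le\frac{32\,e^{53}}{\alpha}.
$$
Letting $M\to\infty$ proves \eqref{goal}.
\end{proof}

\subsection{A bound valid at all points}

\begin{prop}\label{max}
Suppose that $\ell_n\le\kappa/n$ for all $n$, and let $p\in[0,1]^\N$. Almost
surely,
$$
\sup_{t\in\T}\ \sum_{n\ge4}\frac1{n^2}
\exp\Big(\sum_{k\le n}(1-p_k)\ell_k\Big)
\prod_{k\in\Xi(t),\ k\le2\kappa n}p_k\ <\infty.
$$
\end{prop}

\begin{proof}
For $A>0$, the family $\{E:\Theta_{M,p}(E)\ge A\}$ is closed and hereditary.
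Proposition \ref{first} therefore gives
\begin{equation}\label{weak}
P\Big(\sup_t\Theta_{M,p}(\Xi(t))\ge A\Big)\le8/A.
\end{equation}
Let $4\le n\le M$ and $v\in(\frac1{n+1},\frac1n]$. Then $\ell_k>v$ implies
$k\le2\kappa n$, and
$$
\sum_{k\le M}(1-p_k)h_k(v)\ge\sum_{k\le n}(1-p_k)\ell_k-1-4\sum_k\ell_k^2.
$$
So the sum of the terms with $n\le M$ in the statement is at most
$C\,\Theta_{M,p}(\Xi(t))$, where $C$ does not depend on $M$ or $t$. Apply
\eqref{weak}, then let $M\to\infty$ and $A\to\infty$.
\end{proof}

\section{Necessary conditions for covering every point often}

\begin{prop}\label{billard}
If $\Sigma(\bn)<\infty$, then almost surely there is a point $t$ such that
$$
\#\big(\Xi(t)\cap\Lambda\cap[1,n]\big)\le\sigma(n)+O(1).
$$
\end{prop}

\begin{proof}
If $\Lambda$ is finite, there is nothing to prove. If the schedule is finite,
then the series \eqref{shepp} converges, and Shepp's theorem gives a point which
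is covered finitely often. So we may assume that there are infinitely many heavy
blocks. Their union is $\Lambda$. We discard the other arcs and renumber, so that
$k_i=i$ and all blocks are heavy.

For $i\ge0$, put
$$
A_i=L_i+\sum_B\log\phi_{\ell(B)}\big(\ell(B\setminus[1,i])\big).
$$
Blocks disjoint from $[1,i]$ contribute $0$, and $A_0=0$. Blocks contained in
$[1,i]$ contribute $-\log\ell(B)$, and all contributions are nonpositive. Hence
\begin{equation}\label{A}
\sum_{i\ge1}i^{-2}e^{A_i}\le\Sigma(\bn)<\infty.
\end{equation}
By \eqref{lip}, $A_i-A_{i-1}\ge\frac23\ell_i$. So $(A_i)$ is increasing, and
$\frac23i\ell_i\le A_i=O(\log i)$. In particular $\sum\ell_i^2<\infty$.

Consider Billard's integrals for the first $r$ blocks,
$$
Z_r=\int_\T\prod_{j\le r}\frac{1_{H_{B_j}(t)}}{P(H_{B_j}(t))}\,dt,\qquad
\E Z_r=1.
$$
Different blocks are independent, so
$$
\E Z_r^2=2\int_0^{1/2}K_r(u)\,du,\qquad
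K_r(u)=\prod_{j\le r}\frac{P(H_{B_j}(0)\cap H_{B_j}(u))}{P(H_{B_j}(0))^2}.
$$
Fix $u>0$, and let $i$ be the number of $k\le n_r$ with $\ell_k>u$. In the
notation of Lemma \ref{block}, the numbers $s$ of the first $r$ blocks add up to
$L_i-iu$, and the number $w$ of such a block $B$ is
$$
w=\ell(B\setminus[1,i])+u\,\#(B\cap[1,i]).
$$
Lemma \ref{block} and \eqref{lip} give $K_r(u)\le Ce^{A_i-2iu/3}$, where
$C=\exp(8\sum\ell_k^2)$. As $(A_j)$ is increasing,
$$
e^{A_i-2iu/3}\le(1-e^{-2u/3})\sum_{j\ge i}e^{A_j-2ju/3}
\le u\sum_{j\ge0}e^{A_j-2ju/3}.
$$
The last expression depends neither on $i$ nor on $r$. Since
$\int_0^\infty ue^{-2ju/3}du=9/(4j^2)$ for $j\ge1$, \eqref{A} shows that
$\sup_r\E Z_r^2<\infty$. By the Cauchy--Schwarz inequality,
$\inf_rP(Z_r>0)>0$.

Let $F_r$ be the set of points lying in at most one arc from each of the first
$r$ blocks. These sets are compact and decreasing, and $F_r\ne\emptyset$ when
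$Z_r>0$. So their intersection is nonempty with positive probability. Its points
satisfy $N_n(t)\le\sigma(n)+1$ for all $n$. We conclude by Lemma \ref{01}.
\end{proof}

\section{Proofs of Theorems \ref{T1}, \ref{T2}, \ref{T3} and Corollary \ref{C1}}

\subsection{Proof of Theorem \ref{T1}}
Suppose that $\Sigma(\bn)<\infty$. Condition on the arcs indexed by $\Lambda$,
and fix a point $t$ given by Proposition \ref{billard}. The arcs of the light
blocks are independent of these. Moreover
\begin{equation}\label{light}
\sum_{k\le n,\ k\notin\Lambda}\ell_k\le16(\sigma(n)+1).
\end{equation}
The partial sums of independent indicator variables are almost surely
$O(1+\text{their mean})$. Hence $N_n(t)=O(\sigma(n)+1)$ almost surely, by
\eqref{light}. If $\sigma(n)=O(g(n))$, this gives $N_n(t)=O(g(n))$. If
$\sum a_{n_j}<\infty$, Lemma \ref{abel} gives $\sum a_n\chi_n(t)<\infty$.

Conversely, suppose that with positive probability $\sum a_n\chi_n(t)$ converges
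at some point. For $K$ large, Proposition \ref{first} applies to the first family
in \eqref{fam}. The resulting set $\xi$ satisfies $\sum a_kx_k\le K$. Proposition
\ref{sched} provides a schedule with $\Sigma(\bn)<\infty$, and by Lemma
\ref{abel},
$$
\sum_ja_{n_j}\le K_0(a_1+K)<\infty.
$$
Finally, suppose that with positive probability $N_n(t)=O(g(n))$ at some point.
Use the second family in \eqref{fam}, with $h=Kg$ and $K$ large. Then
$x_1+\cdots+x_n\le Kg(n)$, and the schedule of Proposition \ref{sched} satisfies
$\sigma(n)=O(g(n))$. \qed

\subsection{Proof of Theorem \ref{T2}}
It suffices to prove the upper bound at one point and the lower bound uniformly
at all points.

\emph{Upper bounds.} We take the schedule $\lfloor e^{y_j}\rfloor$, $j\ge j_0$,
with $y_j$ chosen below and $j_0$ so large that all blocks are heavy. We index
the blocks by $j\ge j_0$. Then $\Lambda=\N$. By Proposition \ref{billard}, we
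only need to check that $\Sigma(\bn)<\infty$ and to compute $\sigma(n)$. Let
$\Sigma_j$ be the part of the series with
$\lfloor e^{y_j}\rfloor\le n<\lfloor e^{y_{j+1}}\rfloor$.

In case (1), take $y_j=\exp(\rho^j+j)$. Then $\ell(B_j)\ge y_j/2$, and
$$
\Sigma_j\le C\,\frac{2^j\,y_{j+1}^{1+\beta}}{y_1\cdots y_j}=e^{-j^2/2+O(j)},
$$
because $\rho+\cdots+\rho^j=(1+\beta)(\rho^{j+1}-\rho)$. Also
$\sigma(n)=\log\log\log n/\log\rho+O(1)$.

In case (2), take $y_1=1$ and $y_{j+1}=e^{y_j}$. Again $\ell(B_j)\ge y_j/2$, and
$$
\Sigma_j\le C\,\frac{2^j\log y_{j+1}}{y_1\cdots y_j}
=\frac{C\,2^j}{y_1\cdots y_{j-1}},
$$
which is summable. Also $\sigma(n)=\log^*n+O(1)$.

In case (3), put $\delta=(1-\gamma)/\gamma$ and
$y_j=(\delta j\log j)^{1/\gamma}$. Then
$\ell(B_j)\ge c\,j^\delta(\log j)^{1/\gamma}$ for some $c>0$, so
$$
\sum_{j_0\le i\le j}\log\ell(B_i)\ge\delta j\log j+j\log\log j-O(j).
$$
The corresponding terms $n^{-2}e^{L_n}$ add up to at most
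$Cy_{j+1}\exp(y_{j+1}^\gamma)=\exp(\delta j\log j+O(\log j))$. So
$\sum\Sigma_j<\infty$. Finally,
$\sigma(n)\sim(\log n)^\gamma/((1-\gamma)\log\log n)$.

\emph{Lower bounds.} In all three cases $n\ell_{2n}\le L_{2n}-L_n=O(1)$, so
Proposition \ref{max} applies. Write $y(k)=3+\log k$.

In cases (1) and (2), the latter corresponding to $\beta=-1$, take
$p_k=1/(y(k)\log^2y(k))$. Then $\sum p_k\ell_k<\infty$. For a point $t$, let
$m_1<m_2<\cdots$ be the elements of $\Xi(t)$, and put $z_j=y(m_j)$. In
Proposition \ref{max}, keep only the terms with $2\kappa n<m_{j+1}$. For all $t$
and all $j\ge0$ we obtain
$$
\sum_{4\le n<m_{j+1}/(2\kappa)}\frac{(\log n)^\beta}{n}
\le A'\prod_{i\le j}z_i\log^2z_i,
$$
where $A'$ is random but independent of $t$ and $j$. It follows by induction that
all the $m_j$ are finite. Moreover, for some $A\ge e$ independent of $t$ and $j$,
the numbers $P_j=A\prod_{i\le j}z_i\log^2z_i$ satisfy
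$$
z_{j+1}^{1+\beta}\le P_j\ \ \text{in case (1)},\qquad
\log z_{j+1}\le P_j\ \ \text{in case (2)}.
$$

In case (1), the numbers $S_j=\log P_j\ge1$ satisfy
$$
S_{j+1}\le\rho S_j+2\log\frac{S_j}{1+\beta}.
$$
This first gives $\log S_j=O(j+1)$. Dividing by $\rho^{j+1}$ and summing then
gives $S_j=O(\rho^j)$. So $\log z_j=O(\rho^j)$, uniformly in $t$. For
$j=N_n(t)+1$ we have $m_j>n$, and the lower bound follows.

In case (2), $P_{j+1}\le P_j^3e^{P_j}\le e^{4P_j}$, whence
$8P_{j+1}\le\exp(8P_j)$. So $\log^*m_j\le j+O(1)$ uniformly in $t$, and we
conclude in the same way.

In case (3), take $p_k=y(k)^{\gamma-1}/\log y(k)$. Then
$\sum_{k\le n}p_k\ell_k=o((\log n)^\gamma)$, and
$\log(1/p_k)\le(1-\gamma+o(1))\log\log n$ for all $k\le4\kappa n$. In Proposition
\ref{max}, keep the terms with indices between $n$ and $2n$. Uniformly in $t$,
$$
(1-o(1))(\log n)^\gamma\le
(1-\gamma+o(1))\,N_{\lfloor4\kappa n\rfloor}(t)\log\log n+O(1).
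$$
This is the required bound. \qed

\subsection{Proof of Corollary \ref{C1}}
The partial sums of $\sum1/(n\log n\log\log n)$ are $\log\log\log n+O(1)$. Apply
Theorem \ref{T2}(1) with $\beta=0$. If the series in the corollary diverges, use
Lemma \ref{abel} and the lower bound at every point. If it converges, use Lemma
\ref{abel} and the upper bound at $t_0$. \qed

\subsection{Proof of Theorem \ref{T3}}
We localize as in \cite{FKa}. Let $U$ be an open arc of length at most $1/2$, and
let $F\subset U$ be a nondegenerate closed arc. For large $n$, every arc of
length $\ell_n$ which meets $F$ lies in $U$. Let $\mu$ be a probability measure
with density $m_f$ on $U$; it exists because $m_f\le1$.

Identify $U$ with an interval of $\mathbb R$. The map $t\mapsto m_ft$ sends
$\mu|_U$ to Lebesgue measure on the arc $m_fU$, and multiplies lengths by $m_f$.
So, apart from finitely many indices, the sets $\Xi(t)$, $t\in F$, for centers of
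law $\mu$ have the same joint law as the sets $\Xi(m_ft)$ in the uniform model
with lengths $m_f\ell_n$.

By Lemma \ref{comp}, passing from $\mu$ to the density $f$ can only enlarge these
sets, again apart from finitely many indices. Finitely many arcs $F$ cover $\T$.
So every lower bound valid at all points carries over from the uniform model.

If $f=m_f$ almost everywhere on $U$, we may take $\mu$ to be the law of the
centers itself. By Lemma \ref{01}, rarely covered points of the uniform model,
when they exist, can almost surely be found in $m_fF$. They give the required
points in $F$. \qed

\end{document}
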